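\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,array}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rev}{\operatorname{rev}}
\newcommand{\clip}[1]{\langle #1\rangle}

\title{An $n^{11/42-\varepsilon}$ Lower Bound for Linear-Size Additive Spanners\\ via Multiscale Testing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\varepsilon>0$ we construct undirected unweighted $n$-vertex graphs on which every spanner with $O(n)$ edges has additive stretch $\Omega(n^{11/42-\varepsilon})$. The exponent $11/42>0.2619$ improves on the exponent $2/21$ of Lu, Vassilevska Williams, Wein and Xu \cite{LVWX22} and on the later exponent $3/17<0.1765$ of Bodwin, Hoppenworth, Vassilevska Williams, Wein and Xu \cite{BHVWX24}. The bound holds even for spanners with $n^{1+\delta}$ edges, for some $\delta=\delta(\varepsilon)>0$.

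The main idea is to replace the alternation product by a schedule of \emph{tests} at many time scales. Each coordinate of a vertex is tested about once every $T$ stages, where $T$ is the cost of changing it. Expensive tests are rare, and many paths share the edges that implement them.
\end{abstract}

\section{Introduction}\label{sec:intro}

A spanner of a graph is a sparse subgraph with nearly the same distances \cite{PS89}. We study how accurate a spanner can be when its number of edges is linear, which is the least that connectivity allows.

\paragraph{Additive Spanners of Linear Size.}
Let $G=(V,E)$ be an undirected unweighted graph on $n$ vertices. A subgraph $H$ is a spanner with \emph{additive stretch} $\beta$ if
\[\dist_H(u,v)\le \dist_G(u,v)+\beta\qquad\text{for all }u,v\in V.\]
Stretch $6$ is always possible with $O(n^{4/3})$ edges \cite{BKMP10}. Abboud and Bodwin \cite{AB17} showed that any polynomial saving in size forces polynomial stretch. Table~\ref{tab:bounds} lists bounds on the stretch at size $O(n)$.

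\begin{table}[ht]
\centering
{\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l|c|}
\hline
\textbf{Citation} & \textbf{Additive Stretch}\\ \hline
Pettie \cite{Pet09} & $\widetilde O(n^{9/16})$\\ \hline
Bodwin \& Vassilevska W. \cite{BV21} & $O(n^{3/7+\varepsilon})$\\ \hline
Tan \& Zhang \cite{TZ23} & $O(n^{0.403})$\\ \hline\hline
Abboud \& Bodwin \cite{AB17} & $\Omega(n^{1/22})$\\ \hline
Huang \& Pettie \cite{HP18} & $\Omega(n^{1/11})$\\ \hline
Lu, Vassilevska W., Wein, Xu \cite{LVWX22} & $\Omega(n^{2/21})$\\ \hline
Bodwin \& Hoppenworth \cite{BH22} & $\Omega(n^{1/7})$\\ \hline
Bodwin, Hoppenworth, Vassilevska W., Wein, Xu \cite{BHVWX24} & $\Omega(n^{3/17})$\\ \hline
\textbf{New} & $\Omega(n^{11/42-\varepsilon})$\\ \hline
\end{tabular}}
\caption{Spanners with $O(n)$ edges: upper bounds (top) and lower bounds (bottom).}
\label{tab:bounds}
\end{table}

\paragraph{Lower Bound Constructions.}
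The lower bounds in the table use a family of \emph{critical paths} with designated subpaths, which we call \emph{lanes}. Three properties are needed.
\begin{enumerate}
\item[(P1)] The lanes are pairwise edge-disjoint.
\item[(P2)] Their total length is much larger than the number of vertices.
\item[(P3)] Any route between the ends of a critical path that misses many of its lanes is much longer than that path.
\end{enumerate}
They are obtained from the \emph{obstacle product} \cite{AB17}. One starts from an outer graph with unique shortest paths, built from lattice vectors in convex position \cite{Alo02,Hes03,CE06}, subdivides its edges, and replaces its vertices by dense inner graphs. Subdivision is needed for (P3), but it adds vertices and so works against (P2). The \emph{alternation product} \cite{Hes03,AB17}, improved in \cite{LVWX22,VXX24,BHVWX24}, reduces this loss by letting many critical paths share each subdivided edge.

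\subsection{Results}

\begin{restatable}[Spanner lower bound]{theorem}{thmmain}\label{thm:main}
For every $\varepsilon>0$ there is $\delta>0$ such that the following holds for all sufficiently large $n$. There is an undirected unweighted graph on $n$ vertices on which every spanner with at most $n^{1+\delta}$ edges has additive stretch at least $n^{11/42-\varepsilon}$.
\end{restatable}

Theorem~\ref{thm:main} improves the spanner theorem of \cite{LVWX22}, and also the bound $\Omega(n^{3/17})$ of \cite{BHVWX24}, which is the best published lower bound that we know of. It does not reach the upper bound $O(n^{0.403})$. For comparison, linear-size \emph{emulators}, which need not be subgraphs, achieve stretch $O(n^{0.191})$ \cite{Hop24}.

The theorem follows from a graph with a quantitative form of (P1)--(P3).

\begin{theorem}[Properties of $G$]\label{thm:G}
Let $L\ge100$ be a fixed integer and let $R=g^{L+2}$, where $g$ is a sufficiently large power of two. There is an undirected unweighted graph $G=G(L,R)$ with a set $\Pi$ of critical paths such that:
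\begin{enumerate}
\item $|V(G)|=O(R^{42L+43})$ and $|\Pi|=(R/2)^{26L+48}$.
\item Every critical path has $R^{11L}$ lanes, each with $R^{5L-4}$ edges. The lanes of all critical paths are pairwise edge-disjoint.
\item If $p\in\Pi$ and $Q$ is a path with the same ends and length $|p|+\Delta$, then $\Delta\ge0$, and $Q$ contains all but at most $R^{91}\Delta$ lanes of $p$.
\end{enumerate}
\end{theorem}

\subsection{Organization}
Section~\ref{sec:overview} describes the ideas and Section~\ref{sec:prelim} proves two elementary tools. Section~\ref{sec:construction} constructs $G$ and proves the first two parts of Theorem~\ref{thm:G}. Section~\ref{sec:detour} proves the third part. Section~\ref{sec:application} deduces Theorem~\ref{thm:main}, and Section~\ref{sec:conclusion} discusses the remaining gap.

\section{Technical Overview}\label{sec:overview}

This section is informal. We write $\sigma=R^L$ and ignore factors $R^{O(1)}$ whose exponent does not depend on $L$.

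\paragraph{States, Prices and Thresholds.}
The graph is layered, and a vertex of a layer is a \emph{state} consisting of up to about $26L$ base-$R$ digits. Most digits are \emph{registers}, arranged in three tracks $F,A,B$. Each register has a \emph{price}, and a critical path has a \emph{slope} $\alpha\in(0,1)$ on each track. An elementary step offers to increment a register of price $P$ at extra length $\xi P$. The path accepts exactly when $\xi<\alpha$, and deciding the other way costs $P|\alpha-\xi|$ against a linear potential. Threshold steps of this kind come from the hopset and shortcut lower bounds of Bodwin and Hoppenworth \cite{BH23}; see also \cite{VXX24}.

Each of the $\sigma^{11}$ \emph{stages} of the graph contains dense lattice graphs, similar to the inner graphs of \cite{HP18,BH22}. In every stage each state has a private lane of length $\sigma^5$.

\paragraph{Testing at Many Scales.}
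A route can avoid the lanes of a critical path by changing one digit and then running parallel to it. The obstacle product prevents this by making every change of outer vertex cost as much as the target stretch. We allow a change to have a smaller cost $T$, but we \emph{test} that digit once every $T$ stages. For this purpose the digit is also made a digit of a slope, so that a wrong value forces a wrong decision at some threshold. Every $T$ stages spent with a wrong value then cost about $T$.

Tests increment registers, and these registers must be tested in turn. We let the cheap registers of $A$ and $B$ be tested by the expensive registers of the same two tracks. Those registers are needed anyway to receive carries, so the additional tests add no digits to the state.

\paragraph{Paying for High Prices.}
A high price means long subdivided edges. A digit that is being tested can, however, be erased for a few layers and then restored, which merges many states. A step that occurs once every $T$ stages, at a moment when $E$ digits are erased, can have price $\sigma^5TR^E$ without using more vertices than the lanes. Prices can therefore grow faster than the time scale.

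Once every $\sigma^3$ stages we use an analogue of alternation. One group of digits is tested by $B$ as it is erased, and another is tested by $A$ as it is restored, so each test runs while the other group is absent. Altogether there are $\sigma^{26}\cdot\sigma^{11}\cdot\sigma^5=\sigma^{42}$ vertices, and the stretch is $\sigma^{11}$.

\section{Preliminaries}\label{sec:prelim}

Paths are simple. Asymptotic notation hides factors depending only on $L$, and $g$ is large in terms of $L$. Put
\[U=g^L,\qquad R=g^{L+2},\qquad W=R^{3L}=U^{3L+6},\qquad K=U^2R^{11L}=U^{11L+24}.\]
These are powers of two, and
\begin{equation}\label{eq:UR}
R^L=U^{L+2},\qquad R^{j-2m}\le U^j\le R^j\quad\text{for }0\le j\le m(L+2).
\end{equation}

\subsection{Slopes and Bit Reversal}
Let $D=\{R/4,\dots,3R/4-1\}$. The \emph{slope} with digits $d_1,\dots,d_m\in D$ is $\alpha=\sum_i d_iR^{-i}+R^{-m}/2$. For $0\le x\le m$ the fractional part of $R^x\alpha$ lies in $[1/4,3/4]$. Hence
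\begin{equation}\label{eq:gap}
|\alpha-\xi|\ge R^{-x}/4\qquad\text{for every multiple $\xi$ of }R^{-x}.
\end{equation}

For $M=2^m$, let $\rev_M(\nu)$ be obtained by reversing the $m$ bits of $\nu\bmod M$. We use a standard property of this sequence, which is the van der Corput sequence.

\begin{lemma}\label{lem:rev}
Let $I$ be a set of consecutive integers and let $o\ge0$ be an integer. The number of pairs $(\nu,j)$ with $\nu\in I$, $0\le j<o$ and $j\equiv\rev_M(\nu)\pmod M$ is within $2\log_2M$ of $|I|o/M$. It equals $|I|o/M$ if $M$ divides $|I|$.
\end{lemma}
\begin{proof}
Any $M$ consecutive values of $\nu$ contribute exactly $o$. The fewer than $M$ remaining values split into at most $2\log_2M$ dyadic intervals. Bit reversal maps a dyadic interval of size $2^r$ onto a residue class modulo $M/2^r$ in $\{0,\dots,M-1\}$. So this interval contributes $2^ro/M$ up to an error of $1$.
\end{proof}

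\subsection{Trees with Prescribed Depths}
The next lemma realizes many weighted choices with few vertices. It follows the idea of Steiner shallow-light trees \cite{ES15,Sol15}.

\begin{lemma}\label{lem:tree}
Let $\Lambda$ be a power of two. Let $X_1,\dots,X_m\in[0,\Lambda)$ be distinct integers, and let $w_1,\dots,w_m$ be integers with $|w_i|\le\Lambda$ and $|w_i-w_j|\le|X_i-X_j|$. There is an unweighted rooted tree with $O(\Lambda\log(2\Lambda))$ vertices and leaves $1,\dots,m$, in which leaf $i$ has depth $8\Lambda-4+w_i$ and leaves $i,j$ have distance at least $2|X_i-X_j|$.
\end{lemma}
\begin{proof}
Create a node for each dyadic interval $I\subseteq[0,\Lambda)$ that contains some $X_i$, and let $w(I)=w_i$ for one such $i$. The intervals of size $1$ are the leaves. Join $I$ to its parent interval $I'$ by a path of length $4|I|+w(I)-w(I')$, which lies between $2|I|$ and $6|I|$. Join $[0,\Lambda)$ to a new root by a path of length $4\Lambda+w([0,\Lambda))$.

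The depths telescope to the stated values, and the intervals of each size use at most $6\Lambda$ edges. If $I$ is the smallest interval containing $X_i$ and $X_j$, then the path between these leaves uses both connections from $I$ to its children. Each has length at least $|I|>|X_i-X_j|$.
\end{proof}

\section{The Multiscale Construction}\label{sec:construction}

We first describe a process that acts on a list of variables, and then turn it into a graph.

\subsection{Variables}

There are $4L$ \emph{lane digits} $c_1,\dots,c_{4L}$, with values in $D$. There are also three \emph{tracks} of \emph{registers}, with values in $\{0,\dots,R-1\}$:
\[F=(f_{-L},\dots,f_{3L+5}),\qquad A=(a_0,\dots,a_{9L+20}),\qquad B=(b_0,\dots,b_{9L+20}).\]
In total there are $N=26L+48$ variables. The registers $f_j$ with $j<0$ are \emph{inner}. The lane digits and the inner registers are the $5L$ \emph{block variables}. The $4L$ registers $a_j,b_j$ with $j<2L$ are \emph{low}.

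Each register $\omega$ has a \emph{scale} $s(\omega)$, a \emph{price} $P(\omega)$ and a \emph{rank} $q(\omega)$, as follows. We write $\clip j=\min(\max(j,L),3L)$.
\begin{center}
{\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|c|}
\hline
\textbf{Register} & \textbf{Scale} & $\log_R$ \textbf{of price} & \textbf{Rank}\\ \hline
$f_j$, $j<0$ & $U^j$ & $5L+j-7$ & $3L$\\ \hline
$f_j$, $j\ge0$ & $U^j$ & $5L+j+\max(j,L)-80$ & $2L+j+\max(j,L)$\\ \hline
$a_j$, $j<2L$ & $R^{2L}U^j$ & $11L+j+\clip j-40$ & $7L+j+\clip j$\\ \hline
$b_j$, $j<2L$ & $R^{2L}U^j$ & $11L+j+\clip j-40$ & $9L+j$\\ \hline
$a_j,b_j$, $j\ge2L$ & $R^{2L}U^j$ & $11L+j+\clip j-40$ & $11L$\\ \hline
\end{tabular}}
\end{center}
We also put $q(c_x)=\min(x,3L)$ for $x>L$. Changing a variable will cost roughly $R$ to the power of its rank. From one register of a track to the next, the scale grows by a factor $U$ and the price by a factor at least $R\ge2U$. The last registers of $A$ and $B$ have scale $K$.

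List the low registers as $\omega_0,\dots,\omega_{4L-1}$ in nondecreasing order of rank. Each track has a \emph{word}, which is a list of variables:
\begin{align*}
F:&\quad c_1,\dots,c_{3L};\\
A:&\quad c_{3L+1},\dots,c_{4L},\ \ c_1,\dots,c_{3L},\ \ \omega_0,\omega_2,\dots,\omega_{4L-2};\\
B:&\quad f_{-L},\dots,f_{3L+5},\ \ \omega_1,\omega_3,\dots,\omega_{4L-1}.
\end{align*}
A \emph{slope of a track} has one digit for each variable in its word. A slope of $A$ \emph{induces} a slope of $F$, formed by its digits $L+1,\dots,4L$.

\subsection{Moves}

\paragraph{Streams and Flows.}
A \emph{stream} consists of a \emph{base} register $\rho$, a \emph{depth} $x$, and a \emph{period} $\pi$, which is a power of two with $s(\rho)\le\pi\le s(\rho)R^x$. It has a \emph{flow} into $\rho$ and into each later register of the same track. The flow into $\omega$ has period $\pi'=\max(\pi,s(\omega))$ and modulus $M=s(\omega)R^x/\pi'$. Its $\nu$-th execution has the $\pi'/s(\omega)$ \emph{thresholds}
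\[(j+1)/R^x,\qquad 0\le j<R^x,\quad j\equiv\rev_M(\nu)\pmod M.\]
To execute the flow with a slope $\alpha$, do the following for each threshold below $\alpha$: add $1$ to $\omega$ and, if $\omega\ne\rho$, subtract $U$ from the register preceding $\omega$.

Each stream of $F$ also has a \emph{drain}. It is defined like a flow into an imaginary register of scale $W$ following $f_{3L+5}$, but only the subtraction is performed. A drain has period $W$ and one threshold per execution. We do not count drains as flows.

\paragraph{Tests, Carries and Free Moves.}
A \emph{test} with base $\rho$ and depth $x$ owns a stream with this base and depth, and with period $\pi=s(\rho)R^x$. It simultaneously executes all flows of that stream that have period $\pi$. Every multiple of $R^{-x}$ in $(0,1]$ is a threshold of the flow into $\rho$. The tests are the following.
\begin{center}
{\renewcommand{\arraystretch}{1.25}\small
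\begin{tabular}{|c|l|c|c|c|l|}
\hline
 & \textbf{Variables tested} & \textbf{Base} & \textbf{Depth} & \textbf{Period} & \textbf{Type}\\ \hline
T1 & $c_1,\dots,c_L$ together & $f_{-L}$ & $L$ & $U^2$ & erase, restore\\ \hline
T2 & each $c_x$, $L<x\le3L$ & $f_0$ & $x$ & $R^x$ & erase, restore\\ \hline
T3 & $f_{-L},\dots,f_{-1}$ together & $b_0$ & $L$ & $W$ & erase\\ \hline
T4 & $c_{3L+1},\dots,c_{4L}$ together & $a_0$ & $L$ & $W$ & restore\\ \hline
T5 & each $f_j$, $0\le j<2L$ & $b_0$ & $L+j+1$ & $WR^{j+1}$ & erase, restore\\ \hline
T6 & each $f_j$, $j\ge2L$ & $b_{j-L}$ & $L+j+1$ & $WU^{j-L}R^{j+1}$ & check\\ \hline
T7 & each $\omega_m$ & $a_i$ or $b_i$ & $x_m$ & $R^{2L+x_m}U^i$ & check\\ \hline
\end{tabular}}
\end{center}
In T7, $i=2L+\lceil m/4\rceil$, the track is the one whose word contains $\omega_m$, and $x_m$ is the position of $\omega_m$ in that word. Thus $4L<x_m\le4L+7+m/2$.

An erasing test makes its variables \emph{absent}, a restoring test makes them \emph{present} again, and a check leaves them present. The entry ``erase, restore'' stands for two tests, each with its own stream. We call the two T2 tests of depth $3L$ the \emph{switches}.

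The test T4 does some additional work. For each stream of $F$, of depth $x$, we create a \emph{companion} stream with base $a_0$, depth $L+x$ and period $W$. Then T4 also executes the period-$W$ flows of all companions, and it executes all drains with the induced slope of $F$. If a drain has threshold $\xi$, then its companion's flow into $a_0$ has, in the same execution, the thresholds
\begin{equation}\label{eq:companion}
(i+\xi)/R^L,\qquad 0\le i<R^L.
\end{equation}

Every flow that no test executes is executed on its own, and is called a \emph{carry}. Finally there are two \emph{free moves}, of period $W$. The free erasure makes $c_{3L+1},\dots,c_{4L}$ absent, and the free restoration makes the inner registers present. A \emph{move} is a test, a carry or a free move. There are $O(1)$ moves. Their periods are powers of two between $U^2$ and $K$; for T7 this follows from $i\le3L$ and $R^7\le U^8$.

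\paragraph{The Schedule.}
Initially all variables are present. For each time $t=U^2,2U^2,\dots,K$ we perform the following steps, using only the moves whose period divides $t$.
\begin{enumerate}
\item Perform the erasures, carries and checks in nondecreasing order of period. Ties are broken in a fixed way with erasures first. The erasures of period $W$ are ordered: switch, free erasure, T3.
\item Perform the restorations in nonincreasing order of period. Those of period $W$ are ordered: T4, free restoration, switch.
\item Perform a \emph{stage}, which changes no variable.
\end{enumerate}
There are $R^{11L}$ stages. All variables are present during a stage, and the steps next to it are T1 tests. The \emph{root side} of an erasing test is the moment just after it. The root side of any other test or carry is the moment just before it.

\paragraph{Properties of the Parameters.}
Let $d(\omega)$ be the largest depth of a stream with a flow into the register $\omega$.

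\begin{claim}\label{claim:param}
The following hold.
\begin{enumerate}[label=(\alph*)]
\item Every register satisfies $P(\omega)/R^{d(\omega)}\ge R^{q(\omega)-80}$ and $q(\omega)\ge3L$.
\item Suppose a test other than T1, with base $\rho$ and period $\pi$, tests $\omega$. Then $q(\rho)\ge q(\omega)$ and $\pi\le R^{q(\omega)+9}$. If $\omega$ is a register, then $Us(\omega)R^{d(\omega)}$ divides $\pi$.
\item If a move executes a flow into $\omega$, and $E$ variables are absent on its root side, then $P(\omega)/s(\omega)\le R^{5L+E-14}$.
\item No flow or drain changes an absent register, and no test adds to or subtracts from a variable that it tests.
\end{enumerate}
\end{claim}
\begin{proof}
(a) We have $d=L$ for the inner registers and $d=3L$ for the other registers of $F$. For $j<2L$ we have $d(a_j)=4L$ and $d(b_j)\le2L+\clip j+1\le4L$. For $j\ge2L$, the stream of the test of $\omega_m$ reaches index $j$ only if $m\le4(\clip j-2L)$. The streams not belonging to T7 have depth at most $4L+6$. So $d(a_j),d(b_j)\le2\clip j+7$. Now compare with the table of prices.

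(b) The inequality $q(\rho)\ge q(\omega)$ can be read from the tables. For T6 it says $\min(8L+j,11L)\ge2L+2j$, which holds for $j\le3L+5$. For T2--T6 the tables also give $\pi\le R^{q(\omega)+1}$.

For T7, write $q(\omega_m)=8L+z$, where $0\le z<3L$. The number of low registers of rank at most $8L+z$ is $z+1$ if $z<L$. Otherwise it is at most $((L+z)/2+1)+(z-L+1)$. Both quantities are at most $4z/3+2$, so $z\ge3(m-1)/4$. Therefore
\[\log_R\pi\le2L+(2L+m/4+1)+(4L+7+m/2)=8L+3m/4+8\le q(\omega_m)+9.\]

For divisibility it suffices to compare sizes, since both numbers are powers of two. The number $Us(\omega)R^{d(\omega)}$ is at most $R^L$ for an inner register, equals $WU^{j+1}$ for $f_j$ with $j\ge0$, and is at most $R^{6L}U^{2L}$ for a low register. In each case it is at most the period of the test.

(c) The digits $c_1,\dots,c_L$ are absent on every root side. This settles the inner registers, for which $P/s\le R^{5L-7}$.

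Let $\omega=f_j$ with $j\ge0$. By \eqref{eq:UR} the move has period at least $U^j\ge R^{j-6}$, so each $c_x$ with $x\le j-6$ is absent. Hence $E\ge\max(j,L)-6$, while $P/s\le R^{5L+\max(j,L)-74}$.

Let $\omega$ be $a_j$ or $b_j$. The move has period at least $W$, and by the tie-breaking rules all $5L$ block variables are absent on its root side. Its period is also at least $R^{2L}U^j\ge R^{2L+\min(j,3L)-6}$, so each $f_i$ with $0\le i<\clip j-L-6$ is absent. Hence $E\ge4L+\clip j-6$. Since $U^j\ge R^{j-20}$, we get $P/s\le R^{9L+\clip j-20}\le R^{5L+E-14}$.

(d) Only T1 adds to or subtracts from inner registers. The registers $f_j$ with $0\le j<2L$ are changed by flows of period at most $W$, and are erased and restored by moves of larger period. The second assertion is immediate from the table of tests.
\end{proof}

\subsection{The Graph $G$}

\paragraph{Options.}
Fix an execution of a test or carry. Its thresholds are those of its flows, counted with multiplicity. Call two slopes of its track equivalent if no threshold lies between them. An \emph{option} is an equivalence class.

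An option determines the changes to all registers; for drains this follows from \eqref{eq:companion}. An option of a test of depth $x$ determines the first $x$ digits of the slope. Through the word of the track, it thus \emph{prescribes} a value for each tested variable.

For a threshold $\xi$ of a flow into $\omega$, put $J_\xi=P(\omega)$ if $\omega$ is the base of the stream. Otherwise put $J_\xi=P(\omega)-UP(\omega')$, where $\omega'$ precedes $\omega$. Then $P(\omega)/2\le J_\xi\le P(\omega)$. For an option $o$ containing the slope $\alpha$, define
\[Z(o)=\sum_{\xi<\alpha}J_\xi,\qquad w_0(o)=\sum_{\xi<\alpha}J_\xi\,\xi.\]
Thus $Z(o)$ is the sum of the changes to the registers of the track, weighted by their prices. Distinct options have distinct values of $Z$. Let $\Lambda$ be the least power of two with $\Lambda\ge2R^5\sum_\xi J_\xi$. For an assignment $v$ in which the inner registers are present, put
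\[Y(v)=\sum_{j<0}P(f_j)\,v(f_j)<R^{5L-7}.\]

\paragraph{Construction of $G$.}
\begin{itemize}
\item[--] \textbf{Layers.} There is a layer at the start of the schedule and after each step. Its vertices are all assignments of values to the variables then present. Each step joins its two layers by gadgets, whose remaining vertices are new and belong to one gadget only.

\item[--] \textbf{Free moves.} Each vertex of the layer in which the affected variables are present is joined, by a path of length $W$, to its restriction in the other layer.

\item[--] \textbf{Tests and carries.} Let $r$ be a vertex of the layer on the root side and let $o$ be an option. The \emph{leaf} of $(r,o)$ is the vertex of the other layer, if there is one, for which two conditions hold. First, the later vertex arises from the earlier one by the changes of $o$ and the erasure or restoration, if any. Second, the tested variables have the values prescribed by $o$ wherever they are present.

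Connect $r$ to its leaves by the tree of Lemma~\ref{lem:tree}, with positions $R^5Z(o)$ and weights $w(o)$. Here $w(o)=w_0(o)$, with two corrections.
\begin{itemize}
\item For a switch, $o$ consists of one slope $\alpha$. Subtract $\alpha Y(r)$ for the erasing switch and add it for the restoring switch.
\item For T4, subtract $UP(f_{3L+5})\,\xi$ for each drain threshold $\xi$ below the induced slope.
\end{itemize}

\item[--] \textbf{Stages.} For each assignment to the non-block variables we create a \emph{block}, which is a graph on points of $\mathbb Z^2$. Given values of the block variables, put $k=R+c_1$ and $u=c_2+Rc_3$. Let $y$ have base-$R$ digits $c_4,\dots,c_{4L},f_{-L},\dots,f_{-1}$, least significant first. The corresponding \emph{lane} is the path through the points
\[(y,\,2ky+u)+i\cdot(k,k^2),\qquad 0\le i\le\ell:=R^{5L-4}.\]
The block is the union of these lanes. The first point of each lane is joined by an edge to the vertex with the corresponding assignment in the earlier layer, called its \emph{entry}. The last point is joined in the same way to its \emph{exit} in the later layer.
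\end{itemize}

We check that Lemma~\ref{lem:tree} applies. The weights are integers, because all prices on $F$ are multiples of $2R^{3L}$ and all other prices are multiples of $R^{6L+7}$. The correction for a switch is less than $R^{5L-7}$, while its $J_\xi$ are at least $R^{6L-80}/2$. For T4 we have
\begin{equation}\label{eq:drain}
UP(f_{3L+5})\le R^{11L-69},\qquad P(a_0)=R^{12L-40}.
\end{equation}
So every correction is at most half of the smallest $J_\xi$. It follows that $|w(o)-w(o')|\le2|Z(o)-Z(o')|$ and $|w(o)|\le\Lambda$.

\paragraph{Properties of $G$.}

\begin{claim}\label{claim:size}
The graph $G$ has $O(R^{42L+43})$ vertices. Distinct lanes are edge-disjoint, and distinct lanes with the same $k$ are vertex-disjoint.
\end{claim}
\begin{proof}
Since $y<R\ell$ and $k<2R$, a block lies in $[0,3R\ell)\times[0,9R^2\ell)$. It has at most $27R^{10L-5}$ vertices. There are $R^{11L}R^{N-5L}$ blocks, which gives $O(R^{16L+N-5})=O(R^{42L+43})$ vertices. The layers and free moves have only $O(KR^N)$ vertices.

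Consider a test or carry of period $\pi$ with $E$ variables absent on its root side. Each of its $O(1)$ flows has $\pi/s(\omega)$ thresholds, where $\omega$ is the register it flows into. So $\Lambda=O(\pi R^{5L+E-9})$ by Claim~\ref{claim:param}(c). There are $K/\pi$ executions, each with at most $R^{N-E}$ trees. As $K\le R^{11L+2}$, these trees have $O(R^{16L+N-7}\log R)$ vertices in total.

Lanes of a block with different $k$ use different edge vectors. For fixed $k$, the linear form $(y,z)\mapsto2ky-z$ equals $ik^2-u$ at the $i$-th point of a lane. Since $0\le u<k^2$, the point determines $i$ and $u$, and hence the lane.
\end{proof}

\subsection{The Critical Paths}

Give each variable a \emph{label} in $D$. There are $(R/2)^N$ labelings, and each defines a critical path as follows.

Substituting the labels into the three words gives slopes $\alpha_F,\alpha_A,\alpha_B$, where $\alpha_A$ induces $\alpha_F$. The lane digits always equal their labels. The registers evolve by executing every move with these slopes, and an absent register keeps its value. The initial value of a tested register is chosen so that it equals its label at its first test. An untested register starts at its label.

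\begin{claim}\label{claim:paths}
These states define a path in $G$ that traverses one lane in each stage. Different labelings use different lanes in every stage.
\end{claim}
\begin{proof}
Fix a register $\omega$ of scale $s$, and a stream of depth $x$ with a flow into $\omega$. Put $\gamma=\lfloor R^x\alpha\rfloor/R^x<1$, where $\alpha$ is the slope of the track. If $\omega$ is the last register of $A$ or $B$, the stream changes it by at most $1$ in total. Otherwise the stream adds to $\omega$ through one flow, of period $\pi_1$, and subtracts from it through one flow or drain, of period $\pi_2\ge\pi_1$. Suppose these are executed $T_1$ and $T_2$ times in some run of consecutive steps. By Lemma~\ref{lem:rev}, their net effect on $\omega$ is
\begin{equation}\label{eq:net}
\gamma\,(T_1\pi_1-T_2\pi_2)/s+O(U\log R).
\end{equation}
Either both belong to the same move, so that the first term is zero, or $\pi_2=Us$ and $|T_1\pi_1-T_2\pi_2|=O(Us)$. Summing over the $O(1)$ streams, $\omega$ stays within $O(U\log R)<R/4$ of its label. So it stays in $\{0,\dots,R-1\}$.

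Now let the run be one full period $\pi$ of a test of $\omega$. Then $T_1\pi_1=T_2\pi_2=\pi$. By Claim~\ref{claim:param}(b), $T_1$ and $T_2$ are multiples of the respective moduli, so \eqref{eq:net} has no error term and equals zero. Together with Claim~\ref{claim:param}(d), this shows that $\omega$ equals its label whenever it is tested. That is the value prescribed by the option in use. Hence consecutive states are joined in $G$ by a root--leaf path, a path of a free move, or a lane with its two attaching edges.

Finally we recover the labeling from the state in a given stage. The value of a register $\omega$ is its label plus a quantity determined by the first $d(\omega)$ digits of the slope of its track. The lane digits give $\alpha_F$, and hence the labels of all registers of $F$. We then know the first $4L$ digits of $\alpha_A$ and $\alpha_B$, and hence the labels of the low registers. This gives all of $\alpha_A$ and $\alpha_B$, and so all remaining labels.
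\end{proof}

Claims~\ref{claim:size} and~\ref{claim:paths} prove parts 1 and 2 of Theorem~\ref{thm:G}.

\section{The Cost of a Detour}\label{sec:detour}

We now prove part 3 of Theorem~\ref{thm:G}. Fix a critical path $p$, with slopes $\alpha_F,\alpha_A,\alpha_B$. Let $k$ and $u$ be the parameters of its lanes, which are the same in all stages.

\subsection{The Potential}

Call $z-ky$ the \emph{lateral coordinate} of a lattice point $(y,z)$. It is constant along every lane with parameter $k$. Consider two such lanes whose values of $Y$ differ by $mP(f_{-L})$, where $m\ge1$. Since the lane digits lie in $D$, their parameters $y$ differ by at least $mR^{4L-3}/2$. Their lateral coordinates therefore differ by at least
\[mR^{4L-2}/2-R^2\ \ge\ R^4\cdot mP(f_{-L}).\]
By linear interpolation there is a function $h:\mathbb R\to[0,R^{5L-7}]$, with Lipschitz constant $R^{-4}$, that equals $\alpha_FY$ at the lateral coordinate of every lane with parameter $k$. Put
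\[\varphi(y,z)=\frac{2ky-z+u}{k^2}+h(z-ky).\]

For an entry $v$, let $\psi(v)$ be the value of $\varphi$ at the first point of its lane, minus $\alpha_FY(v)$. For an exit $v$, let $\psi(v)$ be the value of $\varphi$ at the last point of its lane, minus $\ell+\alpha_FY(v)$. On other layers put $\psi=0$. Then $|\psi|\le R^{5L}$ everywhere. Moreover $|\psi(v)|\le1$ if $v$ agrees with $p$ on $c_1$, and $\psi(v)=0$ if it agrees with $p$ on $c_1,c_2,c_3$.

The \emph{potential} of a vertex $v$ in layer $i$ is
\[\Phi(v)=C_i+\psi(v)+\sum_\omega\alpha_\omega P(\omega)\,v(\omega),\]
where $\alpha_\omega$ is the slope of $p$ on the track of $\omega$. The sum is over the present registers, except that the inner registers are omitted in the layers between an erasing switch and the following restoring switch. The constants $C_i$ are chosen so that on $p$ the potential is the length traveled along $p$.

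A \emph{pass} is a path between two layer vertices with no other layer vertex on it. It lies in one gadget. The \emph{cost} of a path from a layer vertex $v$ to a layer vertex $v'$ is its length minus $\Phi(v')-\Phi(v)$. The \emph{offset} of a variable at a layer vertex is its value there minus its value on $p$ in the same layer. An absent variable has offset zero.

\subsection{The Cost of a Pass}

\begin{claim}\label{claim:block}
A pass in a block has nonnegative cost. Its cost is at least $R^{-3}$ if it uses a lattice edge other than $\pm(k,k^2)$. If both its ends agree with $p$ on $c_1,\dots,c_L$, and they differ from each other in a block variable $\omega$, then its cost is at least $R^{q(\omega)-8}$.
\end{claim}
\begin{proof}
Extend $\Phi$ to the block as $\varphi$ plus a constant. The constant can be chosen so that $\Phi$ increases by $1$ from each entry to its lane and from each lane to its exit. These edges, and the edges $\pm(k,k^2)$, have cost $0$ or $2$.

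Consider an edge $\pm(k',k'^2)$ with $k'\ne k$. It changes the linear part of $\varphi$ by $\pm(1-(k'-k)^2/k^2)$. It changes the lateral coordinate by $\lambda=k'|k'-k|\ge R$ in absolute value. Its cost is at least
\[(k'-k)^2/k^2-\lambda R^{-4}\ \ge\ \lambda/(8R^3)-\lambda R^{-4}\ \ge\ \lambda R^{-4}.\]
This proves the first two assertions. It also shows that a pass costs at least $R^{-4}$ times its change in lateral coordinate.

For the last assertion, the parameters $y$ of the two ends differ by at least $R^{4L-3}/2$ if their inner registers differ. Otherwise they differ by at least $R^{x-4}/2$, where $c_x$ is the last differing lane digit. In both cases the difference is at least $R^{q(\omega)-4}/2$, and the lateral coordinates differ by $k$ times as much.
\end{proof}

A pass outside the blocks is \emph{clean} if it goes from the earlier layer to the later one and, in the case of a tree, uses the same option as $p$. Otherwise it is \emph{dirty}. In a free move, a clean pass costs $0$ and a dirty pass costs $2W$.

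Every dirty pass in a tree \emph{crosses} at least one threshold, in the following sense. A forward pass crosses the thresholds between its option and the option of $p$. A pass between two leaves crosses the thresholds between their options. A backward pass crosses all thresholds.

\begin{claim}\label{claim:treepass}
A clean pass in a tree costs $0$. If a dirty pass crosses a threshold of a flow into $\rho$, in a stream of depth $x$, then it costs at least $P(\rho)/(16R^x)$.
\end{claim}
\begin{proof}
\emph{Forward passes.} Let $\alpha$ be the slope of $p$ on the track of the move, and let $\alpha'$ belong to the option of the pass. The pass made by $p$ in this step costs $0$. Comparing the two values of $w_0-\alpha Z$, our pass costs $S+e$, where
\[S=\sum_{\xi\text{ crossed}}J_\xi\,|\alpha-\xi|\]
and $e$ collects the remaining terms. We show that $|e|\le S/2$. By \eqref{eq:gap} and $J_\xi\ge P(\rho)/2$, this proves the claim for forward passes. The term $e$ is zero except in the following four cases, and in each of them it is zero for a clean pass.
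\begin{enumerate}
\item \emph{T1.} Here $|e|=|\psi(v)|$ for the leaf $v$. If $\alpha$ and $\alpha'$ have the same first digit, then $|e|\le1$, while $S\ge R^{3L-7}/4$ for a dirty pass. Otherwise, by \eqref{eq:gap}, there is an interval of length $1/(4R)$ between them at distance at least $1/(4R)$ from $\alpha$. The thresholds of the flow into $f_0$ have spacing $U^{-2}$, so one lies in this interval. Thus $S\ge P(f_0)/(8R)\ge2R^{5L}\ge2|e|$.

\item \emph{A switch.} The inner registers leave or enter the potential. With the weight correction this gives $|e|=|\alpha-\alpha'|Y(r)$, where $r$ is the root. The pass crosses $R^{3L}|\alpha-\alpha'|$ thresholds of the flow into $f_0$. So $S\ge|\alpha-\alpha'|P(f_0)/4\ge2|e|$.

\item \emph{T4.} The drains and the weight correction give $|e|=UP(f_{3L+5})\sum|\alpha_F-\xi|$, summed over the drain thresholds $\xi$ between $\alpha_F$ and the slope induced by $\alpha'$. If $\alpha$ and $\alpha'$ differ in their first $L$ digits, then $S\ge R^{11L-40}/4$ and $|e|=O(R^{11L-69})$ by \eqref{eq:drain}.

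Otherwise let $i=\lfloor R^L\alpha\rfloor=\lfloor R^L\alpha'\rfloor$. For each such $\xi$, the pass crosses the companion threshold $(i+\xi)/R^L$ from \eqref{eq:companion}. The number $R^L\alpha-i$ is within $R^{-3L}/4$ of $\alpha_F$, and $|\alpha_F-\xi|\ge R^{-3L}/2$. So this threshold contributes at least $P(a_0)|\alpha_F-\xi|/(2R^L)$ to $S$. By \eqref{eq:drain}, $|e|\le2R^{-29}S$.

\item \emph{T5.} A register $f_j$ with $j<2L$ leaves or enters the potential, so $|e|\le RP(f_j)\le R^{9L-81}$. A dirty pass has $S\ge P(b_0)/(4R^{3L})=R^{9L-40}/4$.
\end{enumerate}

\emph{Backward passes.} The costs of a pass and its reverse add up to twice its length, and this length is at least $3\Lambda$. The forward cost is at most $3S/2\le\Lambda$. So the backward cost is at least $\Lambda$, which exceeds every $J_\xi$.

\emph{Passes between leaves.} Let $v,v'$ be the leaves and let $\zeta=\sum_{\xi\text{ crossed}}J_\xi$. The pass has length at least $2R^5\zeta$ by Lemma~\ref{lem:tree}. It suffices to show $|\Phi(v)-\Phi(v')|\le R^5\zeta$.

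The registers of the track of the move contribute at most $\zeta$ to this difference. The drains in T4 contribute $O(R^{11L-69})$, and the tested register in T5 contributes at most $R^{9L-81}$. In each case this is less than $\zeta$.

It remains to bound $|\psi(v)-\psi(v')|$ for T1. If $v$ and $v'$ differ in $c_1$, then a threshold of the flow into $f_0$ is crossed, so $\zeta\ge2R^{5L}\ge|\psi(v)-\psi(v')|$. Suppose they agree in $c_1$. Each threshold $\xi$ changes $Y$ by at most $J_\xi$, so $|Y(v)-Y(v')|\le\zeta$. The leaves agree in $c_x$ for $x>L$, so their lane parameters satisfy $|y-y'|\le R^4\zeta+R^L$. Their lattice points differ by $(y-y')(1,2k')$, for some $k'<2R$, plus a vertical vector of length less than $R^2$. Hence the values of $\varphi$ differ by at most $|y-y'|+2$. As $\zeta\ge R^{4L-7}$, we obtain $|\psi(v)-\psi(v')|\le2R^4\zeta$.
\end{proof}

\begin{claim}\label{claim:change}
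All passes have nonnegative cost, and every dirty pass costs at least $R^{3L-81}$. Let $\omega$ be a register that is not inner. A pass costs at least $R^{q(\omega)-81}$ if it changes the offset of $\omega$, or if it is a dirty pass in a test of $\omega$.
\end{claim}
\begin{proof}
The first sentence follows from Claims~\ref{claim:block}, \ref{claim:treepass} and~\ref{claim:param}(a). A dirty pass in a test of $\omega$ crosses a threshold of the flow into the base of the test, so its bound follows from Claim~\ref{claim:param}(a,b).

Any other pass that changes the offset of $\omega$ is a dirty pass in a tree, and the change comes from a flow or a drain. In the first case the pass crosses a threshold of that flow. The flow goes into $\omega$ or the next register, and its stream has depth at most $d(\omega)$. So the cost is at least $P(\omega)/(16R^{d(\omega)})\ge R^{q(\omega)-81}$. In the second case $\omega=f_{3L+5}$, which has rank $8L+10$, and the move is T4. Its streams have depth at most $4L$, so the cost is at least $P(a_0)/(16R^{4L})=R^{8L-40}/16$, which suffices.
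\end{proof}

\subsection{Counting the Missed Lanes}

Let $Q$ be a path with the same ends as $p$ and length $|p|+\Delta$. The costs of its passes are nonnegative and sum to $\Delta$. In particular $\Delta\ge0$.

Let $v_i$ be the last vertex of $Q$ in layer $i$. These vertices occur on $Q$ in the order of their layers, and the pass leaving $v_i$ goes forward. The \emph{start layer} of a stage is the layer just before the restoring T1 test that precedes it. All variables except $c_1,\dots,c_L$ are present there. A stage with start layer $i$ is \emph{wrong in} $\omega$ if $\omega$ has nonzero offset at $v_i$.

\begin{claim}\label{claim:wrong}
For each variable $\omega\notin\{c_1,\dots,c_L\}$, at most $R^{90}\Delta$ stages are wrong in $\omega$.
\end{claim}
\begin{proof}
If $\omega$ is tested, choose one of its tests, and cut $Q$ at $v_i$ for each layer $i$ on the root side of an execution of that test. If $\omega$ is not tested, leave $Q$ as one piece; in this case $q(\omega)=11L$. Assign each stage to the piece containing the vertex $v_i$ of its start layer. By Claim~\ref{claim:param}(b), a piece is assigned at most $R^{q(\omega)+9}$ stages. It is therefore enough to show that a piece with a stage wrong in $\omega$ costs at least $R^{q(\omega)-81}$.

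First suppose $\omega$ is not a block variable. If its offset is zero at the start of the piece, then some pass of the piece changes it. Otherwise the piece starts at a check of $\omega$. Its first pass goes forward through that check with the wrong value of $\omega$, so it is dirty. In both cases Claim~\ref{claim:change} applies.

Now suppose $\omega$ is a block variable. Since $q(\omega)\le3L$, we are done if the piece has a dirty pass. Assume it has none. A pass in a block is preceded by a pass in a T1 tree, and is followed by one unless $Q$ ends. So the piece only moves forward, and both ends of each of its block passes agree with $p$ on $c_1,\dots,c_L$.

The layers of the piece in which $\omega$ is present form an interval, and the offset of $\omega$ is zero at one end of it. Indeed, for a lane digit the interval begins at the start of $p$ or just after a clean restoring test. For an inner register it ends at the end of $p$ or just before a clean pass through T3. Clean passes within the interval preserve the offset. Thus some block pass changes it, and Claim~\ref{claim:block} applies.
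\end{proof}

\begin{proof}[Proof of part 3 of Theorem~\ref{thm:G}]
By Claim~\ref{claim:wrong}, at most $NR^{90}\Delta$ stages are wrong in some variable. Consider any other stage, with start layer $i$. Then $v_i$ lies on $p$. Take the part of $Q$ from $v_i$ to the corresponding vertex for the next stage, or to the end of $Q$. These parts are edge-disjoint, so at most $R^3\Delta$ of them cost $R^{-3}$ or more.

A part of smaller cost has no dirty pass. It follows $p$ to the entry of its lane, and inside the block it uses only lattice edges $\pm(k,k^2)$. It then ends at the end of $p$ or continues with a clean pass through T1. In either case it leaves the block at the exit of a lane with parameter $k$. Such lanes are vertex-disjoint, so it has traversed the whole lane of $p$.

Hence $Q$ misses at most $(NR^{90}+R^3)\Delta\le R^{91}\Delta$ lanes of $p$.
\end{proof}

\section{Application to Additive Spanners}\label{sec:application}

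\thmmain*

\begin{proof}
Choose $L\ge100$ with
\[\frac{11L-91}{42L+43}>\frac{11}{42}-\varepsilon,\qquad\text{and put}\qquad\delta=\frac1{2(42L+43)}.\]
Consecutive admissible values of $R$ differ by the constant factor $2^{L+2}$. So for large $n$ we can choose $R=\Theta(n^{1/(42L+43)})$ such that $G(L,R)$ has at most $n$ vertices. Add isolated vertices to reach exactly $n$.

By Theorem~\ref{thm:G}, the lanes of the critical paths are edge-disjoint, have equal length, and contain
\[(R/2)^{26L+48}\cdot R^{11L}\cdot R^{5L-4}=\Omega(R^{42L+44})=\Omega(n^{1+2\delta})\]
edges in total. A subgraph $H$ with at most $n^{1+\delta}$ edges therefore contains at most half of these lanes. So some critical path $p$ has at least $R^{11L}/2$ lanes that are not contained in $H$.

By part 3 of Theorem~\ref{thm:G}, every path in $H$ between the ends of $p$ has length at least $|p|+R^{11L-91}/2$. Their distance in $G$ is $|p|$. The additive stretch of $H$ is thus at least $R^{11L-91}/2$, which is at least $n^{11/42-\varepsilon}$ for large $n$.
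\end{proof}

\section{Conclusion}\label{sec:conclusion}

\paragraph{Limitations of the Construction.}
Write $\sigma=R^L$ and keep only leading exponents. The words of $A$ and $B$ have length $6L$. For their last digits to be tested within $\sigma^{11}$ stages, the base of the test must have scale at most $\sigma^5$. At that scale $7L$ variables are absent, so the largest affordable price is $\sigma^5\cdot\sigma^5\cdot\sigma^7=\sigma^{17}$. A wrong decision then costs $\sigma^{17}/\sigma^6=\sigma^{11}$, which is exactly the target. A larger target would require testing more registers, and would lengthen the words. This calculation explains our parameters, but it does not show that other schedules cannot do better.

The optimal exponent for linear-size additive spanners lies between $11/42$ and $0.403$, and we leave it open. Our argument counts the edges of a subgraph, so it gives no bound for emulators or shortcut sets.

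\end{document}
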